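\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bG}{\boldsymbol{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\uu}{\mathfrak{u}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\title{Satisfiability of random $d$-regular $k$-uniform hypergraphs for every choice of literals, and the choice number of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
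\maketitle

\begin{abstract}
A $k$-uniform hypergraph carries one \textsc{nae-sat} instance for each choice of literals. Hypergraph $2$-coloring takes all literals positive, and random \textsc{nae-sat} takes them at random. Chang, Kolhe and Sohn (2023) proved a common upper bound $d_\star(k)\sim 2^{k-1}k\log 2$ on the thresholds of these two models over a random $d$-regular hypergraph.

We prove lower bounds that hold for all literals simultaneously, so that the literals may be chosen by an adversary who has seen the hypergraph. For $d\le d_\star(k)-O(k)$, with high probability every choice of literals admits an assignment violating $o(n)$ clauses. For $d\le(\frac12-o_k(1))d_\star(k)$, every choice of literals is exactly satisfiable. Both results come from a superexponential lower tail: throughout the second moment regime, a random instance is far from satisfiable with probability $e^{-\omega(n)}$. This estimate holds for any arity and any number of colors. Applied to graphs, it shows that for every $d\ge3$ the choice number of the random $d$-regular graph exceeds its chromatic number by at most $2$.
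\end{abstract}

\section{Introduction}

We study the satisfiability of a random $d$-regular $k$-uniform hypergraph when the literals are selected after the hypergraph has been drawn. We show that such a selection lowers the threshold degree by at most $O(k)$ if $o(n)$ clauses may be violated, and by at most a factor $2+o_k(1)$ if none may. The same method locates the choice number of random regular graphs up to an additive constant.

Take a $k$-uniform hypergraph with $n$ vertices (variables) and $m$ edges (clauses). A \emph{choice of literals} decides, for each occurrence of a variable in a clause, whether it is negated. An assignment in $\{0,1\}^n$ \emph{violates} a clause if the $k$ literals of the clause all take the same value. With no negations, the assignments that violate nothing are the proper $2$-colorings. With independent uniform negations we obtain the random \textsc{nae-sat} model. We say that an event holds \emph{with high probability} (w.h.p.) if its probability tends to one as $n\to\infty$, with all other parameters fixed.

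On the random $d$-regular hypergraph, Ding, Sly and Sun \cite{DSS16} determined the threshold $d_\star(k)$ of random \textsc{nae-sat} for large $k$. Chang, Kolhe and Sohn \cite{CKS23} showed that $d_\star(k)$ is an upper bound for both models and every $k\ge3$. The two bounds agree because the interpolation functional that they use does not depend on the literals. This suggests that satisfiability below the threshold is a property of the hypergraph, which the literals cannot spoil.

The second moment method does not prove this, because it needs the literals to be independent of the hypergraph. A union bound with the usual concentration inequalities fails by a wide margin. Near the threshold there are $\exp(\Theta(k2^kn))$ choices of literals, whereas Azuma's inequality bounds the probability of $\eps n$ unavoidable violations only by $\exp(-c\eps^2n)$ with $c$ small. We show that this probability is in fact below $e^{-Kn}$ for \emph{every} constant $K$.

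To state our results, let $k,q\ge2$ and $p:=q^{1-k}$. Let $\DD$ be the set of probability measures on $[q]^2$ with uniform marginals, and let $\uu$ be the uniform measure on $[q]^2$. Writing $H$ for entropy, define
\begin{equation}\label{eq:d2}
I(\rho):=2\log q-H(\rho),\qquad
\Gamma(\rho):=\log\frac{1-2p+\sum_{c,c'}\rho(c,c')^k}{(1-p)^2}\ge0,\qquad
d_2(k,q):=\inf_{\rho\in\DD\setminus\{\uu\}}\frac{k\,I(\rho)}{\Gamma(\rho)}.
\end{equation}
This is the classical second moment threshold \cite{AM06,AN05}. We use two published estimates:
\begin{equation}\label{eq:known}
d_2(k,2)\ge(2^{k-1}-2)k\log2\quad(k\ge k_0),\qquad\qquad d_2(2,q)\ge2(q-1)\log(q-1)\quad(q\ge3).
\end{equation}
Each says that $\frac dk\Gamma\le I$ on $\DD$ at the stated value of $d$. The first is proved in \cite[Section 2.1]{DSS16}, with $k_0$ an absolute constant, and the second in \cite[Theorem 7]{AN05}.

\begin{thm}\label{thm:main}
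Let $k\ge3$, and let $\bG$ be a uniformly random $d$-regular $k$-uniform hypergraph with $n$ vertices and $m=dn/k$ edges.
\begin{enumerate}
\item[(a)] If $d<d_2(k,2)$ and $\eps>0$, then w.h.p.\ the following holds. For every choice of literals on $\bG$, at least $e^{-\eps n}2^n(1-2^{1-k})^m$ assignments violate at most $\eps n$ clauses.
\item[(b)] If $k\ge4$ and $d<d_2(k-1,2)$, then w.h.p.\ every choice of literals on $\bG$ is satisfiable.
\end{enumerate}
\end{thm}

Part (a) is nearly sharp. For $d>d_\star(k)$, the argument of \cite{CKS23} shows that with random literals every assignment violates a linear number of clauses: it gives a negative free energy at a finite temperature, and for larger $d$ the first moment suffices. Since $d_\star(k)\le2^{k-1}k\log2$, the estimate \eqref{eq:known} leaves a gap of at most $2k\log2$ for $k\ge k_0$. The relative gap is $O(2^{-k})$.

Part (b) places the threshold for exact satisfiability under all literals between $(\frac12-o_k(1))d_\star(k)$ and $d_\star(k)$. By comparison, the local lemma covers only $d=O(2^k/k)$, and this order is optimal for arbitrary hypergraphs \cite{GST16}.

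For $k=2$ the role of the literals is played by lists. The \emph{choice number} $\ch(G)$ is the least $s$ such that, whenever each vertex of $G$ is given a list of $s$ colors, $G$ can be properly colored from the lists. Let $q(d)$ be the least integer $q\ge3$ with $d<2(q-1)\log(q-1)$. Kemkes, P\'erez-Gim\'enez and Wormald \cite{KPW10} proved that for $d\ge3$ the random $d$-regular graph $G_{n,d}$ w.h.p.\ has chromatic number $q(d)-1$ or $q(d)$.

\begin{thm}\label{thm:list}
For every $d\ge3$, w.h.p.\ $\ch(G_{n,d})\le q(d)+1$. Consequently, w.h.p.
\[
\chi(G_{n,d})\le\ch(G_{n,d})\le\chi(G_{n,d})+2.
\]
For the binomial random graph, w.h.p.\ $\ch(G(n,D/n))=(1+o_D(1))\,D/(2\log D)$, where $o_D(1)\to0$ as $D\to\infty$.
\end{thm}

\begin{remark}
Our results stop short in two respects. We do not treat the degrees between $d_2(k,2)$ and $d_\star(k)$, so we do not locate the exact threshold for any $k$. We also do not know whether the $\eps n$ violated clauses in Theorem \ref{thm:main}(a) can be removed for $d\ge d_2(k-1,2)$. Our proof of (b) repairs them by local changes, and one half of $d_\star(k)$ is where all solutions are predicted to freeze \cite{BDSZ16}.
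\end{remark}

\subsection{Related work}

Second moment lower bounds for \textsc{nae-sat}, hypergraph $2$-coloring and graph coloring go back to Achlioptas and Moore \cite{AM06} and Achlioptas and Naor \cite{AN05}. For regular graphs they were sharpened in \cite{KPW10,CEH16}, and interpolation bounds in the other direction are given in \cite{ACG22}. In the Erd\H{o}s--R\'enyi setting, the existence of the threshold for every $k$ was recently proved by Carenini \cite{Car26} for $k$-\textsc{sat} and by Zakharov \cite{Zak26} for \textsc{nae-sat} and $2$-coloring. See also \cite{Pan26,AV26} for a variational formula and for upper bounds. All these works take the constraints to be fixed in advance or random.

Coloring under adversarial permutations of the colors is known as correspondence coloring. It was introduced by Dvo\v{r}\'ak and Postle \cite{DP18} and extended to hypergraphs by Bernshteyn and Kostochka \cite{BK19}. Alon, Krivelevich and Sudakov \cite{AKS99} found the order of magnitude of the choice number of random graphs. Its asymptotic equality with the chromatic number was proved by Kahn for dense graphs (see \cite{Alo93}), and in \cite{KSVW03} for edge probability at least $n^{-1/3+\eps}$. For bounded degree, the best earlier upper bound that we know is $(1+o_d(1))d/\log d$. It comes from the theorems of Molloy \cite{Mol19} and Bernshteyn \cite{Ber19} on triangle-free graphs, and is twice the chromatic number.

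Very thin lower tails for free energies are familiar from mean-field spin glasses; see Talagrand \cite{Tal07} and, for predictions on sparse graphs, Parisi and Rizzo \cite{PR10}. We are not aware of an earlier superexponential bound for satisfiability at bounded degree.

Several of our tools are borrowed. Obtaining a superexponential bound by showing that many steps of an exposure must be atypical is common in sparse regularity theory \cite{GKRS07}. Definition \ref{def:source} is a version of the sources of Santha and Vazirani \cite{SV86}. The pinning lemma is due to Montanari \cite{Mon08} and to Raghavendra and Tan \cite{RT12}. Lemma \ref{lem:restore} rests on a first moment entropy inequality for labelings of a random graph, in the spirit of \cite{BS18}. The repairs in Section \ref{sec:repair} combine the closure argument of {\L}uczak \cite{Luc91} with flips along a tree, as in \cite{MR12}.

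\subsection{Proof methods}

Fix $k,q\ge2$ and $d\ge1$. Let $V=[n]$ be the set of variables, let $\HH=V\times[d]$ be the set of half-edges, and put $N=dn$. Write $v(e)$ for the variable of $e\in\HH$.

\begin{defn}
A \emph{clause} is an element of $\HH^k$. A \emph{formula} of length $m$ is a sequence of $m$ clauses in which no half-edge is used twice. A \emph{labeling} $\pi$ assigns a permutation $\pi_e$ of $[q]$ to each half-edge. Given $\pi$, an assignment $\sigma\in[q]^V$ and a clause $a=(e_1,\dots,e_k)$, put
\[
\sigma_e:=\pi_e(\sigma_{v(e)}),\qquad \psi_a(\sigma):=1-\one\{\sigma_{e_1}=\dots=\sigma_{e_k}\}.
\]
We say that $\sigma$ violates $a$ if $\psi_a(\sigma)=0$. A formula of length $m$ is \emph{$\eps$-bad for $\pi$} if fewer than $e^{-\eps n}q^n(1-p)^m$ assignments violate at most $\eps n$ of its clauses. It is \emph{$\eps$-bad} if it is $\eps$-bad for some $\pi$.
\end{defn}

For $q=2$ a labeling is a choice of literals. Every hypergraph of maximum degree at most $d$ can be written as a formula, and being $\eps$-bad does not depend on how this is done. A uniformly random formula of length $dn/k$ is the configuration model. It is simple with probability bounded away from zero, and is then a uniform regular hypergraph. Our main estimate is the following.

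\begin{thm}\label{thm:tail}
Let $d<d_2(k,q)$ and $\eps,K>0$. For all large $n$ and all $m\le dn/k$, the number of $\eps$-bad formulas of length $m$ is at most $e^{-Kn}N^{km}$.
\end{thm}

There are at least $(N/e)^{km}\ge e^{-dn}N^{km}$ formulas of length $m$. Hence a uniformly random formula is $\eps$-bad with probability $e^{-\omega(n)}$. In Section \ref{sec:tail} we reduce Theorem \ref{thm:tail} to a statement about formulas whose clauses are drawn adaptively.

\begin{defn}\label{def:source}
A \emph{$\Lambda$-source} is a random formula $(a_1,\dots,a_m)$ such that $\P(a_j=a\mid a_1,\dots,a_{j-1})\le\Lambda N^{-k}$ for all $j$ and all $a\in\HH^k$.
\end{defn}

\begin{prop}\label{prop:source}
Let $d<d_2(k,q)$, $\Lambda\ge1$ and $\eps>0$. For all large $n$, every labeling and every $\Lambda$-source of length $m$, with positive probability the source has at least $e^{-\eps n}q^n(1-p)^m$ solutions.
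\end{prop}

The point is that $\Lambda$ is arbitrary while the range of $d$ does not depend on it. A direct second moment computation loses a factor $\Lambda$ in the rate at which pairs of solutions become correlated. It therefore controls only a batch of about $n/\Lambda$ clauses. After each batch we discard at most half of the weight of the surviving solutions, chosen by a minimum cut, and this removes the accumulated correlation. The discarding step uses only that each variable has degree at most $d$, together with an estimate whose failure is too unlikely for any $\Lambda$-source to cause. The proof is in Section \ref{sec:source}.

To pass from few violations to none we use local sparsity. For a set $A$ of edges of a $k$-uniform hypergraph, let $V(A)$ be the set of vertices that it covers, and let $\ex(A):=(k-1)|A|-|V(A)|$. Cycles are taken in the incidence graph, and the length of a cycle is its number of hyperedges. Call a hypergraph on $n$ vertices \emph{$(C_0,\ell)$-sparse} if
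\begin{itemize}
\item $\ex(A)\le|A|/(2\ell)$ whenever $|A|\le C_0^{-2\ell}n$, and
\item at most $\sqrt n$ edges lie on cycles of length at most $\ell$.
\end{itemize}
This property is preserved when edges are deleted. The next three statements are proved in Section \ref{sec:repair}.

\begin{lemma}\label{lem:sparse}
For the configuration model with parameters $k,d$, and for $G(n,D/n)$, there is a constant $C_0\geq2$ such that for each fixed $\ell\ge2$ the hypergraph is w.h.p.\ $(C_0,\ell)$-sparse.
\end{lemma}

\begin{prop}\label{prop:nae}
Given $k\ge4$, $d$ and $C_0$, there are $\ell$ and $\eps>0$ such that the following holds for large $n$. Let $G$ be a $(C_0,\ell)$-sparse $k$-uniform hypergraph of maximum degree at most $d$. Suppose that, however one vertex is deleted from each edge, the resulting $(k-1)$-uniform formula is not $\eps$-bad with $q=2$. Then every choice of literals on $G$ is satisfiable.
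\end{prop}

\begin{prop}\label{prop:list}
Given $q\ge2$, $d$ and $C_0$, there are $\ell$ and $\eps>0$ such that the following holds for large $n$. If $G$ is a $(C_0,\ell)$-sparse graph of maximum degree at most $d$ that is not $\eps$-bad with $q$ colors, then $\ch(G)\le q+1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (a) is Theorem \ref{thm:tail} with $q=2$, applied to the configuration model. For (b), fix one position in each clause of the configuration model and delete it. The result is a uniformly random $(k-1)$-uniform formula of length $m$, so it is $\eps$-bad with probability $e^{-\omega(n)}$. There are only $k^m$ choices of positions. Hence w.h.p.\ none of them gives an $\eps$-bad formula, and Lemma \ref{lem:sparse} and Proposition \ref{prop:nae} apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:list}]
By \eqref{eq:known} we have $d<d_2(2,q(d))$. The bound for $G_{n,d}$ therefore follows from Theorem \ref{thm:tail}, Lemma \ref{lem:sparse} and Proposition \ref{prop:list}.

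For $G=G(n,D/n)$, the lower bound is the first moment bound on the chromatic number. For the upper bound let $D$ be large and $d=\lfloor D+D^{2/3}\rfloor$. A graph with $j$ edges can be written as a formula in at least $j!$ ways. So the expected number of $\eps$-bad subgraphs of $G$ of maximum degree at most $d$ is at most
\[
\sum_j e^{-Kn}\frac{N^{2j}}{j!}\Big(\frac Dn\Big)^j\le e^{(d^2D-K)n},
\]
which tends to zero for large $K$. Thus w.h.p.\ every subgraph of $G$ of maximum degree at most $d$ has choice number at most $q(d)+1$.

W.h.p.\ the set $X_0$ of vertices of degree above $d$ has size at most $D^{-5}n$. The expected number of $s$-sets spanning at least $3s/2$ edges is at most $(CD^{3/2}(s/n)^{1/2})^s$ with $C$ absolute, so w.h.p.\ there is no such set with $1\le s\le D^{-4}n$. Starting from $X_0$, repeatedly add a vertex with three neighbors in the current set. After $2|X_0|$ steps we would have $3|X_0|$ vertices spanning $6|X_0|$ edges, so the process stops earlier, at a set $X$. The graph $G[X]$ is $2$-degenerate, and we color it first. Every other vertex loses at most two colors from its list. Hence $\ch(G)\le q(d)+3=(1+o_D(1))D/(2\log D)$.
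\end{proof}

\section{Superexponential lower tail by reduction to sources}\label{sec:tail}

In this section we deduce Theorem \ref{thm:tail} from Proposition \ref{prop:source}. The idea is that a family of formulas of density $e^{-Kn}$ supports a source, apart from a small number of forced clauses.

\begin{proof}[Proof of Theorem \ref{thm:tail}]
There are $(q!)^{dn}$ labelings and $K$ is arbitrary, so it suffices to prove the bound for a fixed labeling $\pi$. If $m\le\eps n$, no formula is $\eps$-bad. Otherwise let $\mathcal B\subset(\HH^k)^m$ be the set of formulas that are $\eps$-bad for $\pi$, and suppose that $|\mathcal B|>e^{-Kn}N^{km}$.

For a sequence $x$ of $j\le m$ clauses, let $\varrho(x)$ be the fraction of its $N^{k(m-j)}$ continuations that lie in $\mathcal B$. Then $\varrho(\emptyset)>e^{-Kn}$, and $\varrho(x)$ is the average of $\varrho(xa)$ over $a\in\HH^k$. Choose $L$ with $\eps\log L>K+d$, and extend the empty sequence to length $m$ by the following rule.
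\begin{itemize}
\item If some $a$ satisfies $\varrho(xa)\ge L\varrho(x)$, append the first such $a$. Call this clause \emph{forced}.
\item Otherwise append a uniformly random $a$ among those with $\varrho(xa)\ge\varrho(x)/2$. Call this clause \emph{free}.
\end{itemize}
In the second case the eligible clauses contribute at least $\varrho(x)/2$ to the average, and each has $\varrho(xa)<L\varrho(x)$. So there are at least $N^k/(2L)$ of them.

The value of $\varrho$ stays positive, so the final sequence always belongs to $\mathcal B$. If it has $f$ forced clauses, then $1\ge e^{-Kn}2^{-m}L^f$, and therefore $f\le\eps n$. In particular there are always at least $m':=m-\lfloor\eps n\rfloor$ free clauses. Each forced clause is determined by the free clauses before it, so the first $m'$ free clauses form a $2L$-source.

By Proposition \ref{prop:source}, with positive probability these $m'$ clauses have at least $e^{-\eps n}q^n(1-p)^{m}$ solutions. Each of these solutions violates at most $\eps n$ clauses of the final sequence. This contradicts the definition of $\mathcal B$.
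\end{proof}

\section{Proof of Proposition \ref{prop:source}}\label{sec:source}

Fix a labeling $\pi$ and a $\Lambda$-source. All estimates in this section are uniform in both. We write $\|\cdot\|$ for the Euclidean norm and set $\kappa:=\frac12(1-d/d_2(k,q))\in(0,\frac12]$. Pinsker's inequality gives $I(\rho)\ge\frac12\|\rho-\uu\|^2$ for every probability measure $\rho$ on $[q]^2$. Hence
\begin{equation}\label{eq:gap}
I(\rho)-\frac dk\Gamma(\rho)\ge\kappa\|\rho-\uu\|^2\qquad\text{for all }\rho\in\DD.
\end{equation}

Call $\sigma$ \emph{balanced} if, for every $c\in[q]$, the fraction of half-edges with $\sigma_e=c$ is within $n^{-1/3}$ of $1/q$. For two assignments, let $\rho_{\sigma\tau}$ be the empirical distribution of $(\sigma_e,\tau_e)$ over $e\in\HH$. Define
\[
\Delta_{\sigma\tau}(c,c'):=\frac1N\sum_{e\in\HH}\Big(\one\{\sigma_e=c\}-\frac1q\Big)\Big(\one\{\tau_e=c'\}-\frac1q\Big),\qquad R(\sigma,\tau):=\|\Delta_{\sigma\tau}\|^2.
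\]
Expanding the square gives $R(\sigma,\tau)=N^{-2}\sum_{e,e'}(\one\{\sigma_e=\sigma_{e'}\}-\frac1q)(\one\{\tau_e=\tau_{e'}\}-\frac1q)$. Thus $R$ is a positive semidefinite kernel, and so is $e^{tnR}$ for every $t\ge0$.

For balanced $\sigma,\tau$ we have $R(\sigma,\tau)=\|\rho_{\sigma\tau}-\uu\|^2+O(n^{-1/3})$. Putting $\tilde\psi_a:=\psi_a-(1-p)$, a Taylor expansion around $\uu$ also gives
\begin{equation}\label{eq:xi}
N^{-k}\sum_{a\in\HH^k}\tilde\psi_a(\sigma)\tilde\psi_a(\tau)=\sum_{c,c'}\rho_{\sigma\tau}(c,c')^k-p^2+O(n^{-1/3})\le k^2R(\sigma,\tau)+O(n^{-1/3}).
\end{equation}

Finally, suppose that $\nu$ is a law of $(\sigma,\tau)$ under which $\rho_{\sigma\tau}$ takes a constant value $\rho$. Let $\nu_v$ be the law of $(\sigma_v,\tau_v)$. Then $\rho$ is the average over $e$ of the image of $\nu_{v(e)}$ under $\pi_e\times\pi_e$. By convexity,
\begin{equation}\label{eq:convex}
\|\rho-\uu\|^2\le\frac1n\sum_v\|\nu_v-\uu\|^2.
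\end{equation}

\begin{defn}
For $w:[q]^V\to[0,\infty)$ and $t\ge0$, let
\[
Z(w):=\sum_\sigma w(\sigma),\qquad Y_t(w):=\sum_{\sigma,\tau}w(\sigma)w(\tau)e^{tnR(\sigma,\tau)}\ \ge\ Z(w)^2.
\]
A formula of length $j$ is \emph{$(t,\eps)$-flat} if there is a weight $w$, supported on its balanced solutions, such that
\begin{equation}\label{eq:flat}
\max_\sigma w(\sigma)\le e^{\eps n}q^{-n}(1-p)^{-j},\qquad Z(w)\ge e^{-\eps n},\qquad Y_t(w)\le e^{\eps n}.
\end{equation}
\end{defn}

The first lemma below says that a short batch of clauses costs at most half of the parameter $t$. The second says that the loss can be recovered. Put $\delta:=\kappa/(32\Lambda k^2)$.

\begin{lemma}\label{lem:batch}
For every $\eps'>0$ there is $\eps>0$ such that the following holds for large $n$. Let $j\le j'\le\min(j+\delta n,m)$, and condition on a value of $(a_1,\dots,a_j)$ that is $(\kappa,\eps)$-flat. Then $(a_1,\dots,a_{j'})$ is $(\kappa/2,\eps')$-flat with probability at least $e^{-\eps'n}$.
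\end{lemma}

\begin{lemma}\label{lem:restore}
For every $\eps',K>0$ there is $\eps>0$ such that the following holds for large $n$ and all $j$. At most $e^{-Kn}N^{kj}$ formulas of length $j$ are $(\kappa/2,\eps)$-flat but not $(\kappa,\eps')$-flat.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:source}]
We first check that the empty formula is $(\kappa,\eps_0)$-flat for every $\eps_0>0$ and large $n$. Take $w=q^{-n}$ on the balanced assignments, so that $Z(w)\to1$. Apply subadditivity of entropy, Pinsker's inequality and \eqref{eq:convex} to the uniform law on $\{\rho_{\sigma\tau}=\rho\}$. This shows that the set has at most $q^{2n}e^{-n\|\rho-\uu\|^2/2}$ elements. There are polynomially many values of $\rho$, and $\kappa\le\frac12$, so $Y_\kappa(w)\le e^{o(n)}$.

Choose times $0=j_0\le\dots\le j_r=m$ with gaps at most $\delta n$, where $r=\lceil d/\delta\rceil$. Let $K=d\log\Lambda+2r+1$ and $\eps_r=\eps/2$. For $i=r,\dots,1$, let $\eps_i'\le1$ be the constant that Lemma \ref{lem:restore} provides for $\eps_i$ and $K$. Then let $\eps_{i-1}$ be the constant that Lemma \ref{lem:batch} provides for $\eps'_i$.

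Let $P_i$ be the probability that $(a_1,\dots,a_{j_i})$ is $(\kappa,\eps_i)$-flat, so that $P_0=1$. The source gives probability at most $\Lambda^jN^{-kj}$ to each formula of length $j$. The two lemmas therefore imply
\[
P_i\ge e^{-n}P_{i-1}-\Lambda^{m}e^{-Kn},
\]
and by induction $P_i\ge e^{-2in}$. In particular $P_r>0$. By the first two conditions in \eqref{eq:flat}, a $(\kappa,\eps/2)$-flat formula of length $m$ has at least $e^{-\eps n}q^n(1-p)^m$ solutions.
\end{proof}

\subsection{Proof of Lemma \ref{lem:batch}}

Put $\eta:=\min(\frac14,\frac{\eps'}8)$ and $\eps:=\min(\frac{\eps'}5,\frac{\kappa\eta^2}{8\Lambda k^2})$. Start from a weight $w_j$ satisfying \eqref{eq:flat} with parameters $(\kappa,\eps)$. We update it one clause at a time.

Let $w$ be the current weight, and let $\E_f$ denote expectation over the next clause $a$ given the past. Define
\[
g(\sigma):=\E_f\psi_a(\sigma),\qquad B:=\{\sigma:g(\sigma)<1-p-\eta\},\qquad y:=\frac{w\one_{B^c}}{g},\qquad w':=y\,\psi_a .
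\]
The new weight $w'$ is supported on balanced solutions of the longer formula. Since $p\le\frac12$, we have $y\le4w$ and $w'\le e^{4\eta}w/(1-p)$. So the final weight $w_{j'}$ always satisfies the first condition in \eqref{eq:flat} with parameter $\eps'$.

\smallskip\noindent\emph{Second moment.} Write $|x|_t^2:=\sum_{\sigma,\tau}x(\sigma)x(\tau)e^{tnR(\sigma,\tau)}$, a positive semidefinite quadratic form. The vector $y\psi_a$ has mean $yg$, and $0\le yg\le w$. The mean minimizes the expected squared distance, so
\[
\E_fY_t(w')=|yg|_t^2+\E_f|y(\psi_a-g)|_t^2\le Y_t(w)+\E_f|y\tilde\psi_a|_t^2\le Y_t(w)+\Lambda N^{-k}\sum_{a\in\HH^k}|y\tilde\psi_a|_t^2 .
\]
The last step uses the source condition and the nonnegativity of each term. Put $b:=16\Lambda k^2$. By \eqref{eq:xi}, the bound $y\le4w$, and the inequality $1+bR\le e^{bR}$,
\[
\E_fY_t(w')\le\big(1+O(n^{-1/3})\big)\,Y_{t+b/n}(w).
\]
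Since $b\delta=\kappa/2$, iterating this gives
\begin{equation}\label{eq:second}
\E Y_{\kappa/2}(w_i)\le e^{o(n)}Y_\kappa(w_j)\le e^{\eps n+o(n)}\qquad\text{for }j\le i\le j'.
\end{equation}

\smallskip\noindent\emph{First moment.} We have $\E_fZ(w')=Z(w)-z$, where $z:=\sum_{\sigma\in B}w(\sigma)$. If $z>0$, let $\mu_B$ be the probability measure $w\one_B/z$. Then $\E_f\,\mu_B(\tilde\psi_a)\le-\eta$. By the source condition and \eqref{eq:xi},
\[
\eta^2\le\E_f\big[\mu_B(\tilde\psi_a)^2\big]\le\Lambda k^2\,(\mu_B\otimes\mu_B)(R)+o(1).
\]
Jensen's inequality now gives $Y_{\kappa/2}(w)\ge z^2\exp\big(\frac{\kappa\eta^2}{2\Lambda k^2}n-o(n)\big)\ge z^2e^{4\eps n-o(n)}$. Together with \eqref{eq:second}, this shows that $\E z\le e^{-3\eps n/2+o(n)}$ at every step. Summing over the steps, $\E Z(w_{j'})\ge\frac12e^{-\eps n}$.

\smallskip
By \eqref{eq:second} and the Paley--Zygmund inequality, $Z(w_{j'})\ge\frac14e^{-\eps n}$ with probability at least $e^{-3\eps n-o(n)}$. By Markov's inequality, $Y_{\kappa/2}(w_{j'})>e^{5\eps n}$ with probability at most $e^{-4\eps n+o(n)}$. Since $5\eps\le\eps'$, the lemma follows. \qed

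\subsection{Proof of Lemma \ref{lem:restore}}

We may assume $\eps'\le1$. Put $\zeta:=\eps'/(4d+12)$. We first define a small exceptional set of formulas. We then show that every formula that is $(\kappa/2,\eps)$-flat but not $(\kappa,\eps')$-flat belongs to it. The constant $\eps\le\eps'/10$ is chosen in Step 4.

\smallskip\noindent\emph{Step 1: the exceptional set.} By compactness there is a finite set $\mathcal N$ of strictly positive probability measures on $[q]^2$ such that every probability measure on $[q]^2$ is pointwise at most $e^\zeta\rho$ for some $\rho\in\mathcal N$. A \emph{profile} assigns to each variable $v$ a measure $\rho_v\in\mathcal N$ and a number $h_v$ with $\log h_v\in\zeta\mathbb Z\cap[-1,9]$. There are at most $e^{C_1n}$ profiles, for a constant $C_1$. Put $C_2:=C_1+K+d\log3$, and fix an integer $M>2C_2/\eps'$.

Given a profile, an $M$-tuple $X=((\sigma^i,\tau^i))_{i\le M}$ of pairs of assignments, and a clause $a$, define
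\[
\rho(X):=\prod_{i\le M}\prod_v\rho_v(\sigma^i_v,\tau^i_v),\qquad
\phi_a(X):=\prod_{i\le M}\frac{\psi_a(\sigma^i)\psi_a(\tau^i)}{\prod_{e\in a}h_{v(e)}},\qquad
S(X):=N^{-k}\sum_{a\in\HH^k}\phi_a(X).
\]
For a sequence of clauses, define
\[
\mathcal T(a_1,\dots,a_j):=\sum_{X:\,S(X)\le3}\rho(X)\prod_{l\le j}\phi_{a_l}(X).
\]
Since $\rho(\cdot)$ is a probability measure, the average of $\mathcal T$ over $(\HH^k)^j$ is at most $3^j\le3^{dn}$. Call a formula \emph{exceptional} if $\mathcal T>e^{C_2n}$ for some profile. By Markov's inequality, at most $e^{-Kn}N^{kj}$ formulas are exceptional.

\smallskip\noindent\emph{Step 2: a flow.} Consider a formula of length $j$ that is $(\kappa/2,\eps)$-flat, with weight $w$, but not $(\kappa,\eps')$-flat. Put
\[
\mu:=w/Z(w),\qquad \Theta:=e^{\eps'n},\qquad W(\sigma,\tau):=w(\sigma)w(\tau)e^{\kappa nR(\sigma,\tau)}.
\]
Form a network on two copies of $[q]^V$. The arc from the start node to $\sigma$ has capacity $\Theta\mu(\sigma)$. The arc from $\sigma$ to $\tau$ has capacity $W(\sigma,\tau)$. The arc from $\tau$ to the end node has capacity $\Theta\mu(\tau)$.

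A cut of capacity below $\Theta/2$ consists of sets $U_1,U_2$ with
\[
\Theta\mu(U_1)+\Theta\mu(U_2)+W(U_1^c\times U_2^c)<\Theta/2 .
\]
The restriction of $w$ to $(U_1\cup U_2)^c$ would then have $Z\ge Z(w)/2$ and $Y_\kappa\le\Theta$, so the formula would be $(\kappa,\eps')$-flat. Hence there is no such cut, and there is a flow of value at least $\Theta/2$. Normalizing it gives a probability measure $\nu^0$ on pairs of balanced solutions such that $\nu^0\le2W/\Theta$ and both marginals of $\nu^0$ are at most $2\mu$.

\smallskip\noindent\emph{Step 3: pinning.} Condition $\nu^0$ on the most likely value of $\rho_{\sigma\tau}$. This fixes $R(\sigma,\tau)$ at a value $R_0$.

Write $x_v=(\sigma_v,\tau_v)$, and let $v_1,v_2,\dots$ be independent uniform variables. Let $\theta_t$ be the average over these variables of $H(x_{v_{t+1}}\mid x_{v_1},\dots,x_{v_t})$. This sequence is nonincreasing and lies in $[0,2\log q]$, so $\theta_t-\theta_{t+k}=o(1)$ for some $t\le\log n$. Given the first $t$ coordinates, the average relative entropy between the joint law of the next $k$ coordinates and the product of their marginals is $\sum_{i<k}(\theta_t-\theta_{t+i})=o(1)$. By Markov's and Pinsker's inequalities, we can therefore condition further on the values of at most $\log n$ coordinates, on an event of probability $n^{-O(1)}$, so that the resulting measure $\nu$ satisfies
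\begin{equation}\label{eq:pure}
n^{-k}\sum_{v_1,\dots,v_k}\big\|\nu_{v_1,\dots,v_k}-\nu_{v_1}\otimes\dots\otimes\nu_{v_k}\big\|_1=o(1).
\end{equation}
We have $\nu\le n^{O(1)}\nu^0$. By \eqref{eq:flat} and \eqref{eq:convex},
\begin{equation}\label{eq:atoms}
-\log\max\nu\ \ge\ 2n\log q+2j\log(1-p)+(\eps'-2\eps)n-\kappa\sum_v\|\nu_v-\uu\|^2-o(n).
\end{equation}

\smallskip\noindent\emph{Step 4: the measures $\nu_v$ are close to $\DD$.} Let $\mu'$ be the law of $\sigma$, or of $\tau$, under $\nu$. Then $\mu'\le n^{O(1)}\mu$, and $Y_{\kappa/2}(\mu)\le e^{3\eps n}$. By Jensen's inequality, $(\mu'\otimes\mu')(R)\le6\eps/\kappa+o(1)$.

On the other hand $R\ge(\operatorname{tr}\Delta)^2/q$, and the mean of $\operatorname{tr}\Delta$ under $\mu'\otimes\mu'$ is $\frac1n\sum_v\sum_c(\mu'(\sigma_v=c)-\frac1q)^2$. So the two marginals of $\nu_v$ are within $O(\eps^{1/4})+o(1)$ of uniform, on average over $v$. Correcting them one at a time by optimal couplings, we find $\bar\nu_v\in\DD$ such that $s_v:=\|\nu_v-\bar\nu_v\|_1$ has average $O(\eps^{1/4})+o(1)$.

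By \eqref{eq:gap} and compactness, there is a constant $C_\zeta$ such that
\[
I(\nu_v)-\frac dk\Gamma(\bar\nu_v)-4ds_v-\kappa\|\nu_v-\uu\|^2\ge-\zeta-C_\zeta s_v .
\]
We choose $\eps$ so small that summing over $v$ gives
\begin{equation}\label{eq:sumgap}
\sum_v\Big[I(\nu_v)-\frac dk\Gamma(\bar\nu_v)-4ds_v-\kappa\|\nu_v-\uu\|^2\Big]\ge-2\zeta n .
\end{equation}

\smallskip\noindent\emph{Step 5: the formula is exceptional.} Put
\[
\bar h_v:=\Big(1-2p+\sum_{c,c'}\bar\nu_v(c,c')^k\Big)^{1/k}=\big((1-p)^2e^{\Gamma(\bar\nu_v)}\big)^{1/k}.
\]
Choose a profile with $\nu_v\le e^\zeta\rho_v$ and $0\le\log h_v-\log\bar h_v-4s_v\le\zeta$ for every $v$.

Consider any clause $a$. Give its half-edges independent pairs of values, with laws $\bar\nu_{v(e)}$, and let $\bar\nu^e$ be the image of $\bar\nu_{v(e)}$ under $\pi_e\times\pi_e$. Each of the two assignments violates $a$ with probability exactly $p$. By H\"older's inequality, the probability that both satisfy $a$ is
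\[
1-2p+\sum_{c,c'}\prod_{e\in a}\bar\nu^e(c,c')\le\prod_{e\in a}\bar h_{v(e)}.
\]
The right side is at least $(1-p)^2\ge\frac14$. Replacing $\bar\nu_{v(e)}$ by $\nu_{v(e)}$ changes the probability by at most $\sum_{e\in a}s_{v(e)}$, so the new probability is at most $\prod_{e\in a}h_{v(e)}$.

Now draw $X$ from $\nu^{\otimes M}$. The last bound and \eqref{eq:pure} show that $\E S(X)\le1+o(1)$. By \eqref{eq:pure} again, $\log\rho(X)$ has variance $o(n^2)$, and its mean is at least $-M\sum_v(H(\nu_v)+\zeta)$. Hence, with probability at least $\frac12$,
\[
S(X)\le3\qquad\text{and}\qquad\log\rho(X)\ge-M\sum_v\big(H(\nu_v)+\zeta\big)-o(n).
\]
So at least $\frac12(\max\nu)^{-M}$ tuples $X$ in the support of $\nu^{\otimes M}$ have both properties.

All the assignments in such a tuple are solutions of the formula. Each variable occurs in the formula at most $d$ times, and $\Gamma\ge0$. Therefore
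\[
-\frac1M\sum_{l\le j}\log\phi_{a_l}(X)=\sum_{l\le j}\sum_{e\in a_l}\log h_{v(e)}\le2j\log(1-p)+\sum_v\Big[\frac dk\Gamma(\bar\nu_v)+4ds_v+d\zeta\Big].
\]
Combining these estimates with \eqref{eq:atoms} and \eqref{eq:sumgap}, we obtain
\[
\frac1M\log\mathcal T\ge\big(\eps'-2\eps-(d+3)\zeta\big)n-o(n)\ge\frac{\eps'n}2 .
\]
Since $M\eps'/2>C_2$, the formula is exceptional. \qed

\section{Proofs of Propositions \ref{prop:nae} and \ref{prop:list}}\label{sec:repair}

Both proofs enlarge the set of violated edges until its surroundings form a tree. They then solve the enlarged set afresh and push the changes down the tree. Put $\delta_\ell:=C_0^{-2\ell}/(5\ell)$.

\begin{lemma}\label{lem:closure}
Let $\ell\ge2$ and let $G$ be $(C_0,\ell)$-sparse. Let $B$ be a set of at most $\delta_\ell n$ edges that contains all edges on cycles of length at most $\ell$. Then there is a set of edges $A\supseteq B$ such that
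\begin{enumerate}
\item[(i)] $\ex(A')\le|A'|/4$ for all $A'\subseteq A$;
\item[(ii)] after deleting $A$ and identifying $V(A)$ to a single root vertex, there is no cycle of length at most $\ell$.
\end{enumerate}
In (ii), an edge meeting $V(A)$ twice counts as a cycle of length one.
\end{lemma}

\begin{proof}
Start with $A=B$. While (ii) fails, add the edges of an offending cycle to $A$. Such a cycle must pass through the root, because $B$ contains all short cycles of $G$. If it has $r$ edges, it brings at most $(k-1)r-1$ new vertices, so it raises $\ex(A)$ by at least one.

Initially $\ex(A)\ge-|B|$. If $B\neq\emptyset$, then after $4|B|$ steps we would have $|A|\le(4\ell+1)|B|\le C_0^{-2\ell}n$ and $\ex(A)\ge3|B|>|A|/(2\ell)$. This contradicts sparsity. So the process stops with $|A|\le C_0^{-2\ell}n$, and (i) follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:nae}}

Let $T=d(k-1)+1$, $\ell=2T+1$ and $\eps=\delta_\ell/2$. Greedily give each variable a level in $[T]$, so that the variables of each clause have distinct levels. Shorten each clause by deleting its variable of lowest level.

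Fix any choice of literals. By hypothesis there is an assignment $\sigma$ that violates at most $\eps n$ shortened clauses. Let $B$ consist of the corresponding clauses and the clauses on cycles of length at most $\ell$. Take $A$ from Lemma \ref{lem:closure}.

By (i), in any nonempty $A'\subseteq A$ the number of variables occurring exactly once is at least
\[
2|V(A')|-k|A'|\ge(k-\tfrac52)|A'|>|A'|.
\]
So some clause of $A'$ has two variables that occur in no other clause of $A'$. Remove such clauses from $A$ one at a time, and then treat them in reverse order, giving the two private literals different values. This reassigns $V(A)$ so that every clause of $A$ is satisfied.

By (ii), the clauses outside $A$ within $T$ steps of the root form a tree. Each of them has a unique parent variable. Process them from the root outward, and whenever a clause is violated, flip its variable of lowest level.

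Consider a clause that is violated when it is processed. Its shortened version was satisfied by $\sigma$, and among its variables only the parent can have changed. Hence the parent was flipped and is not the lowest variable of the clause. Flipping the lowest variable satisfies the clause. Levels strictly decrease along every chain of flips, so no chain has more than $T-1$ steps. Every clause outside $A$ that contains a changed variable is therefore processed. All other clauses outside $A$ remain satisfied. \qed

\subsection{Proof of Proposition \ref{prop:list}}

The constant $\delta_\ell$ decays only exponentially in $\ell$. We can therefore choose $T$ such that, with $\ell=2T+1$,
\[
T\,\frac{(d(q+1))^{T+1}}{(T+1)!}\le\frac{\delta_\ell}3 .
\]
Put $\eps=\delta_\ell/3$.

Let lists $L(v)$ of size $q+1$ be given. For a linear order on the set of all colors, let $r(v)$ be the least color of $L(v)$. Call a path \emph{descending} if $r$ strictly decreases along it. There are at most $nd^T$ paths with $T$ edges, and at most $(q+1)^{T+1}$ ways to select distinct colors from the lists along one of them. Under a uniformly random order, a given selection is decreasing with probability $1/(T+1)!$. We may thus fix an order for which at most $\delta_\ell n/3$ edges lie on descending paths with $T$ edges.

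Identify each reduced list $L(v)\setminus\{r(v)\}$ with $[q]$. For each edge, choose bijections from the reduced lists of its two endpoints to $[q]$ that agree on their common colors. This defines a labeling under which every monochromatic edge is a violated clause. Since $G$ is not $\eps$-bad, there is a coloring $\sigma$ from the reduced lists with at most $\eps n$ monochromatic edges. Note that $r(v)<\sigma(v)$ for all $v$.

Let $B$ consist of the monochromatic edges, the edges on descending paths with $T$ edges, and the edges on cycles of length at most $\ell$. Take $A$ from Lemma \ref{lem:closure}, and put $U=V(A)$. By (ii), the edge set of $G[U]$ is $A$. By (i), every subgraph of $G[U]$ has average degree at most $8/3$, so $G[U]$ is $2$-degenerate. Hence it has a proper coloring $\tau$ from the full lists.

Define sets of vertices outside $U$ by
\begin{align*}
X_1&:=\{u\notin U:\ \sigma(u)=\tau(v)\text{ for some neighbor }v\in U\},\\
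X_{i+1}&:=\{u\notin U:\ \sigma(u)=r(v)\text{ for some neighbor }v\in X_i\}.
\end{align*}
A vertex of $X_i$ is the end of a descending path with $i-1$ edges that avoids $U$. Hence $X_i=\emptyset$ for $i>T$. Let $X=\bigcup_iX_i$. Color $U$ by $\tau$, color $X$ by $r$, and color all other vertices by $\sigma$.

We check that this coloring is proper. Edges inside $U$ are properly colored by $\tau$. Edges with no endpoint in $U\cup X$ are not in $B$, so they are properly colored by $\sigma$. An edge with exactly one endpoint in $U\cup X$ is properly colored, since otherwise its other endpoint would belong to $X$.

It remains to consider an edge joining $X$ to $U\cup X$. By (ii), the vertices within distance $T$ of the root induce a tree, and $X_i$ lies at depth $i$ in it. So the edge joins some $u\in X$ to its parent, and it is the edge through which $u$ entered $X$. The new color of the parent is then $\sigma(u)$, while the new color of $u$ is $r(u)\ne\sigma(u)$. \qed

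\subsection{Proof of Lemma \ref{lem:sparse}}

The expected number of cycles of length at most $\ell$ is bounded, which gives the second condition. For the first, we count sets of $s$ edges covering $v=(k-1)s-x$ vertices, where $x\ge1$. The expected number of such sets is at most
\[
\Big(\frac{em}s\Big)^s\Big(\frac{en}v\Big)^v\Big(\frac vn\Big)^{ks}\quad\text{in the configuration model},\qquad
\Big(\frac{en}v\Big)^v\Big(\frac{eDv^2}{2sn}\Big)^s\quad\text{in }G(n,D/n).
\]
Both are at most $C^s(ks/n)^x$, for a constant $C\ge1$ that does not depend on $\ell$. Take $C_0=4kC^2$. If $s\le C_0^{-2\ell}n$ and $x>s/(2\ell)$, then $(ks/n)^{x/2}\le(2C)^{-s}$. The expected number is then at most $2^{-s}(ks/n)^{x/2}$, and the sum over all such $s$ and $x$ is $O(n^{-1/2})$. \qed

\end{document}
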